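\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{nota}[teo]{Remark}
\newtheorem{ex}[teo]{Example}

\DeclareMathOperator{\co}{\mathsf{co}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Nc}{\mathcal{N}}

\begin{document}

\title{Compensated Convex Transforms and\\ the Optimal Exponent in the Weak Harnack Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The weak Harnack inequality of Krylov--Safonov theory bounds an $L^p$ norm of a non-negative
supersolution of a non-divergence form elliptic equation in $\R^n$ by its infimum. We study how the
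optimal exponent $p_n(K)$ depends on the ellipticity ratio $K$. Known arguments give a lower bound of
order $K^{1-n}$, whereas the fundamental solution of Pucci's operator gives an upper bound of order
$K^{-1}$. We close this gap up to a power of $\log K$ by proving that
$c\,K^{1-n}\le p_n(K)\le K^{1-n}(\log K)^{C}$ for large $K$, with $c$ and $C$ depending only on $n$.
Thus for every $n\ge3$ and all large $K$ the fundamental solution does not determine the exponent.
In the plane it does, and $p_2(K)=2/(K-1)$. We also show that the optimal constant in the growth
lemma for sets of density one half is $\exp(K^{n-1+o(1)})$. The lower bounds follow by measuring, at
all scales, the set on which the lower compensated convex transform is attached to the function.
For the upper bound we construct smooth supersolutions, for smooth diagonal coefficients, whose
valleys are about $\log\log K$ nested networks of thin tubes.
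\end{abstract}

\footnotesize
{\bf Keywords}: \textit{Compensated convex transforms, ridge transform, contact set, semiconcave
function, weak Harnack inequality, growth lemma, Pucci operator, optimal exponent}

\medskip
{\bf Mathematics Subject Classification}: 35J15, 35B45, 35D40, 52A41
\normalsize

\section{Introduction and main results}

Compensated convex transforms were introduced by Zhang \cite{Z} as one-sided approximations of a
given function. Zhang, Crooks and Orlando \cite{ZCO} applied them to semiconvex and semiconcave
functions. They showed that the appropriate transform is local, is of class $C^{1,1}$, and coincides
with the function at each Alexandrov point once the scale parameter is large. They then read off the
strength of a singularity from the rate at which the transform approaches the function. In this paper
the lower transform appears, through its contact sets, in the lower bounds for a question in elliptic
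regularity theory.

\medskip
Consider a non-negative function $u$ with $\tr(A(x)D^2u)\le0$, where $A$ is measurable and
$I\le A\le KI$. By the work of Krylov and Safonov \cite{KS} and Trudinger \cite{T}, some $L^p$ norm of
$u$ is locally controlled by its infimum; see \cite[Theorem 4.8]{CC} for viscosity supersolutions.
This is the weak Harnack inequality, from which the H\"older estimate and the Harnack inequality are
derived. For equations in divergence form it holds for all $p<n/(n-2)$, whatever the value of $K$
\cite[Theorem 8.18]{GT}. In non-divergence form the exponent depends on $K$, and the problem is to
find how.

\medskip
Several neighbouring exponents are better understood. Pucci's conjecture on the exponent in the
Aleksandrov maximum principle has recently been proved \cite{CTW,HW}. For the exponent in Lin's
$W^{2,\varepsilon}$ estimate \cite{Li}, polynomial lower bounds in $1/K$ were found by Le \cite{Le} and
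Mooney \cite{Mo}, and Nascimento and Teixeira \cite{NT1} obtained one of order $K^{1-n}$. In \cite{NT2}
they proved the conjecture of Armstrong, Silvestre and Smart \cite{ASS} on its value in the plane, and
treated a three-dimensional regime as well. The arguments behind these lower bounds also control the
size of $u$. Upper bounds do not transfer in this way, because a function with very large second
derivatives may be bounded. The best upper bound for the weak Harnack exponent that we know of comes
from the fundamental solution and has order $K^{-1}$. For $n\ge3$ this leaves the power of $K$ open.

\medskip
We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $|E|$ for Lebesgue measure. Throughout, $n\ge2$
and $K\ge1$. For a symmetric matrix $X$ with eigenvalues $e_i$, Pucci's minimal operator is
\[
\M(X)=\inf_{I\le A\le KI}\tr(AX)=\sum_i e_i^+-K\sum_i e_i^- .
\]

\begin{defi}
Let $\Sc$ be the set of continuous functions $u:B_6\to[0,\infty)$ such that $\M(D^2u)\le0$ in the
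viscosity sense and $\min_{\bar B_1}u\le1$. The {\bf weak Harnack exponent} and the {\bf growth
constant} are
\begin{align*}
p_n(K)&=\sup\Big\{p>0:\ \sup_{u\in\Sc}\int_{B_1}u^p\,dx<\infty\Big\},\\
\Gamma_n(K)&=\sup\Big\{t>0:\ |\{u\ge t\}\cap B_1|\ge\tfrac12|B_1|\ \text{for some }u\in\Sc\Big\}.
\end{align*}
\end{defi}

The radius $6$ is only a matter of convenience. The following classical example is the benchmark for
both quantities.

\begin{ex}\label{Ex.Fund}
Suppose $\gamma_0=(n-1)K-1>0$. Then $\M(D^2|x|^{-\gamma_0})=0$ for $x\ne0$, so
$\min\{|x|^{-\gamma_0},N\}\in\Sc$ for every $N\ge1$. Consequently
\begin{equation}\label{Eq.Radial}
p_n(K)\le\frac{n}{(n-1)K-1},\qquad \log\Gamma_n(K)\ge\frac{(n-1)K-1}{n}\,\log2 .
\end{equation}
For the Laplacian the first bound is the exact exponent $n/(n-2)$.
\end{ex}

Our main result shows that \eqref{Eq.Radial} is far from the truth when $n\ge3$.

\begin{teo}\label{Thm.Main}
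There are constants $C$ and $K_0$, depending only on $n$, with the following properties.
\begin{itemize}
\item[$(i)$] Let $K\ge1$ and $\theta=\frac1{2n}(1+K)^{1-n}$. Every $u\in\Sc$ satisfies
\[
|\{u>t\}\cap B_1|\le C\,t^{-\theta},\qquad t>0 .
\]
\item[$(ii)$] Let $K\ge K_0$ and $\delta=K^{1-n}(\log K)^C$. Then $\delta<1/3$, and for every integer
$k\ge1$ there is $u_k\in\Sc\cap C^\infty(B_6)$ with $u_k(0)=1$ and
\[
|\{u_k\ge e^k\}\cap B_1|\ge\tfrac34(1-\delta)^k|B_1| .
\]
Moreover, $\tr(A_kD^2u_k)<0$ in $B_6$ for a smooth diagonal matrix field $A_k$ with $I\le A_k\le KI$.
\end{itemize}
\end{teo}

\begin{coro}\label{Coro.Order}
There are $c,C>0$, depending only on $n$, such that for $K\ge K_0$
\[
\frac{c}{K^{n-1}}\le p_n(K)\le\frac{(\log K)^C}{K^{n-1}},\qquad
\frac{K^{n-1}}{(\log K)^C}\le\log\Gamma_n(K)\le C\,K^{n-1}.
\]
In particular, for $n\ge3$ and all large $K$ both inequalities in \eqref{Eq.Radial} are strict.
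\end{coro}

In two dimensions we can give the exact exponent, and it is the one predicted by
Example \ref{Ex.Fund}.

\begin{teo}\label{Thm.Plane}
For every $K>1$ we have $p_2(K)=2/(K-1)$.
\end{teo}

\begin{nota}
\begin{itemize}
\item[(i)] The main new result is Theorem \ref{Thm.Main}$(ii)$. The order of $\theta$ in part $(i)$ is
the one given by the methods of \cite{Mo,NT1}. We include a proof because the bound on $\Gamma_n(K)$
needs a constant independent of $K$. The middle step in the proof of Theorem \ref{Thm.Plane} is a form
of the planar Hessian estimate of \cite{NT2}, and we claim no novelty for that step. Measuring contact
sets of paraboloids goes back to Cabr\'e \cite{Ca} and Savin \cite{Sa}.
\item[(ii)] Our construction uses two familiar devices. One is the addition of periodic correctors, as
in Evans' perturbed test functions \cite{Ev} and in laminate constructions such as \cite{CFM}. The other
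is the repetition of one block in many small cells, as in \cite{ASS}. Correctors alone make second
derivatives large and leave the function almost unchanged. What is added here is a periodic profile
that grows exponentially away from a network of tubes, together with the nesting of such networks.
\item[(iii)] By It\^o's formula, the diffusion with generator $\tr(A_kD^2)$ started at $0$ reaches
$\{u_k\ge e^k\}$ before leaving $B_6$ with probability at most $e^{-k}$. Hence a set filling half of
$B_1$ can be hit with probability as small as $\exp(-K^{n-1}/(\log K)^C)$.
\item[(iv)] For $n\ge3$ we do not determine the exact value of $p_n(K)$, nor whether a logarithmic
factor is really present. The functions $u_k$ are supersolutions only, so they give no new bound on the
Harnack constant or the H\"older exponent of solutions.
\end{itemize}
\end{nota}

The following picture may help the reader; it is not used in the proofs. The estimate behind
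Theorem \ref{Thm.Main}$(i)$ is efficient only if the transform touches $u$ along narrow valleys, with
one negative curvature and $n-1$ positive curvatures about $K$ times larger. A diffusion that is $K$
times faster along a valley than across it can follow a lattice of tubes of relative width about
$K^{-1/2}$. These tubes occupy a fraction $K^{-(n-1)/2}$ of the volume. Seen from a larger scale, the
lattice behaves like a medium with ellipticity ratio $K^{1/2}$, inside which the same thing can be done
again. The fraction that remains is then $K^{-(n-1)(1/2+1/4+\cdots)}=K^{1-n}$.

\medskip
Section \ref{Sec.Prel} contains the statements of the auxiliary results. All proofs are in
Section \ref{Sec.Prfs}.

\section{Some preliminary results}\label{Sec.Prel}

Unless stated otherwise, $C$ denotes a constant depending only on $n$, which may change from line to
line.

\medskip
Let $f:\R^n\to[0,\infty)$ be semiconcave, that is, $f-\Lambda|\cdot|^2$ is concave for some
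$\Lambda\ge0$. Its lower compensated convex transform and its ridge transform \cite{Z,ZCO} are
\[
C^l_\lambda(f)=\co[f+\lambda|\cdot|^2]-\lambda|\cdot|^2,\qquad R_\lambda(f)=f-C^l_\lambda(f)\ge0,
\]
where $\co$ is the convex envelope. For $a>0$ we put
\[
Z_a=\{R_{a/2}(f)=0\},\qquad \Theta(x)=\inf\{a>0:\ x\in Z_a\}\in[0,\infty].
\]
By Alexandrov's theorem, $f$ has a second order Taylor expansion at almost every point. We call such
points Alexandrov points and denote the Hessian there by $D^2f$. The next lemma rests on the $C^{1,1}$
regularity of the transform; compare \cite[Propositions 1.10 and 2.6]{ZCO}.

\begin{lema}\label{Lem.Area}
Let $f$ be as above and let $a>0$.
\begin{itemize}
\item[$(i)$] A point $x$ belongs to $Z_a$ if and only if there is $\xi\in\R^n$ such that
\begin{equation}\label{Eq.Touch}
f(z)\ge f(x)+\xi\cdot(z-x)-\tfrac a2|z-x|^2\qquad\text{for all }z\in\R^n .
\end{equation}
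We have $Z_a=\{\Theta\le a\}$, and $-\Theta I\le D^2f\le2\Lambda I$ at every Alexandrov point where
$\Theta$ is finite.
\item[$(ii)$] Let $V,D\subset\R^n$ be open. If for each $y\in V$ the function $f+\frac a2|\cdot-y|^2$
attains its minimum at a point of $D$, then
\[
|V|\le\int_{Z_a\cap D}\det\Big(I+\frac{D^2f}{a}\Big)\,dx .
\]
\end{itemize}
\end{lema}

We use standard facts about viscosity solutions from \cite{CC,CIL}: the comparison principle,
solvability of the Dirichlet problem for $\M$ in an annulus with continuous data, and Harnack's
inequality for non-negative solutions of $\M(D^2v)=0$. We also use inf-convolutions. If $u\ge0$ is
uniformly continuous on a closed set $E$, then
\begin{equation}\label{Eq.InfConv}
f(x)=\min_{z\in E}\big\{u(z)+|x-z|^2/\tau\big\}
\end{equation}
is non-negative and semiconcave, and on $E$ it increases to $u$ as $\tau\downarrow0$. Suppose that
$\M(D^2u)\le C_0$ in the interior of $E$, for a constant $C_0$. Then on any compact subset of the
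interior, and for small $\tau$, the inequality $\M(D^2f)\le C_0$ holds at all Alexandrov points.

\medskip
The following barrier estimate takes the place of the locality property \cite[Proposition 2.3]{ZCO},
which requires a Lipschitz bound.

\begin{lema}\label{Lem.Low}
Let $u\in\Sc$ and $\gamma=(n-1)K$. For $y\in B_2$ and $0<r<1$ we have
$\min_{\bar B_r(y)}u\le4(3/r)^\gamma$.
\end{lema}

We turn to the ingredients of the construction. Put
\[
L_l=K\partial_{ll}+\sum_{i\ne l}\partial_{ii},\qquad l=1,\dots,n .
\]
We call a smooth function $u$ a {\bf strict supersolution} if $\min_lL_lu<0$ at every point. This
implies $\M(D^2u)<0$. Let $d(s)$ be the distance from $s\in\R$ to $\Z$. The network of tubes of
radius $r$ is
\[
\Nc_r=\{y\in\R^n:\ d(y_l)>r\ \text{for at most one index }l\}.
\]
It is $\Z^n$-periodic, and its measure in a period cell is at most $n(2r)^{n-1}$.

\medskip
Fix an even function $\varphi_0\in C_c^\infty(-1,1)$ that is non-increasing on $[0,\infty)$ and has
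integral one. Given $0<w\le1/100$ and $\mu\ge1/w$, let $\varphi$ be the $1$-periodic function equal to
$w^{-1}\varphi_0(s/w)$ on $[-\frac12,\frac12]$. Let $\psi$ be the even $1$-periodic function with
\[
\psi''=\varphi-1,\qquad\psi(0)=0,
\]
and define the periodic profile
\begin{equation}\label{Eq.P}
P(y)=e^{\psi(y_1)+\dots+\psi(y_n)}\sum_{i<j}\frac1{e^{-\mu\psi(y_i)}+e^{-\mu\psi(y_j)}} .
\end{equation}

\begin{lema}\label{Lem.P}
With this notation the following hold.
\begin{itemize}
\item[$(i)$] $0\le\varphi\le C/w$ and $0\le\psi\le d/2$. For $1\le k\le3$ we have
$|\psi^{(k)}|\le C\mu^{k-1}$ and $|D^kP|\le C\mu^kP$.
\item[$(ii)$] $P(y)\le C\exp\big(\frac\mu2\max_id(y_i)\big)$ everywhere, and $P\ge\frac12e^{3\mu w}$
outside $\Nc_{10w}$.
\item[$(iii)$] If $d(y_l)=\max_id(y_i)\ge w$, then $\varphi(y_l)=0$ and
$\partial_{ll}P(y)\le-\frac34P(y)$.
\end{itemize}
\end{lema}

In the next definition, $h_l$ should be thought of as an upper bound for $\partial_{ll}u$, and $a$ as
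the available amount of concavity.

\begin{defi}
Let $\kappa,B\ge1$. A pair of smooth maps $h=(h_1,\dots,h_n):\R^n\to\R^n$ and $a:\R^n\to(0,\infty)$ is
{\bf $(\kappa,B)$-admissible} if, at every point,
\begin{equation}\label{Eq.Adm}
\min_lh_l\le-a,\qquad\max_lh_l\le\kappa a,\qquad
\max_l\big(|h_l|+|\nabla h_l|\big)+|\nabla a|\le Ba .
\end{equation}
\end{defi}

For the rest of the construction $K$ is large in terms of $n$, and
\[
G=(\log K)^5 .
\]
The following proposition inserts one network. Away from the network it multiplies the concavity by
$e^G$, while the length scale shrinks only by a power of $BK$.

\begin{prop}\label{Prop.Step}
There is $C_1=C_1(n)\ge1$ such that the following holds for all sufficiently large $K$. Let
$G/\sqrt K\le w\le1/100$ and let $(h,a)$ be $(G^2/w,B)$-admissible. Let
$\frac12(BK)^{-4}<\eta\le(BK)^{-4}$ and put $B'=(BK)^6$. Then there are smooth functions $\phi$ and
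$a'$ on $\R^n$ such that, with $h'_l=h_l+\partial_{ll}\phi$:
\begin{itemize}
\item[$(i)$] $(h',a')$ is $(C_1G^2/w^2,B')$-admissible;
\item[$(ii)$] $\frac14a\le a'\le e^{\sqrt K}a$ everywhere, and $a'\ge e^Ga$ outside $\eta\Nc_{10w}$;
\item[$(iii)$] $\phi\ge\eta^2a'$ and $|\phi|+|\nabla\phi|+|D^2\phi|\le B'a'$.
\end{itemize}
\end{prop}

Nesting about $\log\log K$ networks produces the block that we shall repeat. Let $Q=(0,1)^n$.

\begin{prop}\label{Prop.Block}
For all sufficiently large $K$ there are numbers $M$ and $\rho\in(0,1)$ with $M\rho^2\ge K$, a
non-negative function $b\in C_c^\infty(Q)$, and a set $E\subset Q$ that is a finite disjoint union of
translates of $\rho Q$, such that
\begin{itemize}
\item[$(i)$] $b-\frac12|x|^2$ is a strict supersolution in $\R^n$;
\item[$(ii)$] $b\ge M$ and $D^2\big(b-\frac12|x|^2\big)=-MI$ on $E$;
\item[$(iii)$] $|E|\ge1-K^{1-n}(\log K)^C$.
\end{itemize}
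\end{prop}

\section{Proofs of results}\label{Sec.Prfs}

The results of Section 1 are proved first, using the statements of Section \ref{Sec.Prel}. The proofs
of those statements follow and do not depend on Section 1.

\medskip
{\bf Proof of Theorem \ref{Thm.Main}.}
\textit{Part $(i)$.} Let $f$ be given by \eqref{Eq.InfConv} with $E=\bar B_5$ and $\tau$ small. It is
enough to prove the estimate for $f$, with a constant independent of $\tau$. Let $\gamma=(n-1)K$, and
note that $2\theta(\gamma+2)\le1$. Put $a_0=144\cdot36^\gamma$, so that $a_0^\theta\le C$. For $a\ge a_0$
define $r=r(a)$ by $ar^2=(3/r)^\gamma$. Then
\[
r=\tfrac1{12}(a/a_0)^{-1/(\gamma+2)}\le\tfrac1{12}(a/a_0)^{-2\theta}.
\]
Since $f\le u$ on $\bar B_5$, Lemma \ref{Lem.Low} gives
\begin{equation}\label{Eq.Low}
\min_{\bar B_r(y)}f\le4ar^2\qquad\text{for }y\in B_2 .
\end{equation}
As $f\ge0$, every minimum point $x$ of $f+\frac a2|\cdot-y|^2$ with $y\in B_2$ therefore satisfies
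$|x-y|\le3r$. So Lemma \ref{Lem.Area}$(ii)$ applies with $D=B_{3/2}$ and $V=B_{3/2-3r}$.

At an Alexandrov point of $Z_a\cap D$ we have $D^2f\ge-\Theta I\ge-aI$ and $\M(D^2f)\le0$. Hence the
smallest eigenvalue of $D^2f$ is non-positive, and the positive eigenvalues add up to at most
$(n-1)K\Theta$. The arithmetic--geometric mean inequality, followed by convexity in
$\Theta/a\in[0,1]$, yields
\[
\det\Big(I+\frac{D^2f}a\Big)\le\Big(1+\frac{K\Theta}a\Big)^{n-1}
\le1+\Big(\frac1\theta-1\Big)\frac\Theta a .
\]
Let $m(a)=|D\setminus Z_a|$ and $H(a)=\int_0^am(s)\,ds=\int_D\min\{\Theta,a\}\,dx$. Then
$\int_{Z_a\cap D}\Theta=H(a)-am(a)$, and Lemma \ref{Lem.Area}$(ii)$ gives
\[
|D|-Cr\le|D|-m(a)+\Big(\frac1\theta-1\Big)\Big(\frac{H(a)}a-m(a)\Big).
\]
Equivalently, $m(a)\le(1-\theta)H(a)/a+C\theta r$. For almost every $a\ge a_0$ it follows that
\[
\big(a^{\theta-1}H(a)\big)'\le C\theta\,a^{\theta-1}(a/a_0)^{-2\theta}.
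\]
Integrating from $a_0$, we obtain $a^{\theta-1}H(a)\le Ca_0^\theta\le C$. Since $m$ is non-increasing,
$m(a)\le H(a)/a\le Ca^{-\theta}$.

Finally, let $x\in Z_a\cap B_1$ and let $\xi$ be as in \eqref{Eq.Touch}. Choose a unit vector $\nu$ with
$\xi\cdot\nu=|\xi|$. By \eqref{Eq.Low} there is $z\in\bar B_r(x+r\nu)$ with $f(z)\le4ar^2$. This point
satisfies $\xi\cdot(z-x)\ge0$ and $|z-x|\le2r$, so \eqref{Eq.Touch} gives $f(x)\le6ar^2\le a$. Thus
$|\{f>a\}\cap B_1|\le m(a)\le Ca^{-\theta}$ for $a\ge a_0$. For $a<a_0$ the estimate is trivial, because
$a_0^\theta\le C$.

\medskip
\textit{Part $(ii)$.} Let $b,M,\rho,E$ be given by Proposition \ref{Prop.Block}. Suppose that $v$ is a
strict supersolution with $D^2v=-aI$ on a cube $x'+\ell Q$, where $a>0$. Consider
\[
v(x)+a\ell^2\,b\Big(\frac{x-x'}\ell\Big).
\]
This function is smooth, is at least $v$, and equals $v$ outside the cube. Inside the cube its Hessian
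is $a(D^2b-I)((x-x')/\ell)$, so it is again a strict supersolution. On $x'+\ell E$ its Hessian is $-aMI$
and it exceeds $v$ by at least $a\ell^2M$.

Start from $v_0=19-\frac12|x|^2$, which is positive in $B_6$. Choose $\ell=\ell(n)$ so that the open
cubes of the grid $\ell\Z^n$ contained in $B_1$ have total measure at least $\frac34|B_1|$. Apply the
operation above in each of them, then in each of the cubes of side $\ell\rho$ that it produces, and so
on. After $k$ rounds we have a strict supersolution $v_k\ge v_0$ with $v_k(0)=19$. We also have
disjoint cubes of side $\ell\rho^k$ in $B_1$, of total measure at least $\frac34(1-\delta)^k|B_1|$, on
which
\[
D^2v_k=-M^kI,\qquad v_k\ge M^{k-1}\big(\ell\rho^{k-1}\big)^2M\ge\ell^2K^k .
\]
For large $K$ we have $\delta<1/3$ and $\ell^2K^k\ge19e^k$. Hence $u_k=v_k/19$ belongs to $\Sc$ and
satisfies the stated estimate.

The open sets $\{L_lu_k<0\}$, $l=1,\dots,n$, cover $B_6$. Let $(\chi_l)$ be a smooth partition of unity
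subordinate to them, and let $A_k$ be diagonal with entries $1+(K-1)\chi_l$. Then
$\tr(A_kD^2u_k)=\sum_l\chi_lL_lu_k<0$. \hfill\qed

\medskip
{\bf Proof of Corollary \ref{Coro.Order}.}
Theorem \ref{Thm.Main}$(i)$ gives $p_n(K)\ge\theta$ and $\log\Gamma_n(K)\le C/\theta$. In the other
direction, $1-\delta\ge e^{-2\delta}$, so
\[
\int_{B_1}u_k^p\,dx\ge\tfrac34|B_1|\,e^{k(p-2\delta)} .
\]
This is unbounded in $k$ when $p>2\delta$, and so $p_n(K)\le2\delta$. For $k=\lfloor1/(3\delta)\rfloor$ we
have $(1-\delta)^k\ge2/3$, and therefore $\log\Gamma_n(K)\ge k$. \hfill\qed

\medskip
{\bf Proof of Theorem \ref{Thm.Plane}.}
The upper bound is \eqref{Eq.Radial}. For the lower bound, fix $0<p<2/(K+1)$ and $u\in\Sc$. Note that
$p<1$. In this proof constants may also depend on $K$ and $p$.

\textit{Step 1: reduction to compact support.} Let $v=u$ on $\bar B_1$. On $B_5\setminus\bar B_1$ let
$v$ solve $\M(D^2v)=0$, with $v=u$ on $\partial B_1$ and $v=0$ on $\partial B_5$. By comparison
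$0\le v\le u$, and hence $v$ is a supersolution in all of $B_5$. The minimum principle gives
$\min_{\partial B_3}v\le1$. By Harnack's inequality, $v\le C_2$ on $\{2\le|x|\le4\}$, with $C_2$
independent of $u$.

Fix $g\in C_c^\infty(B_4)$ with $g\ge0$ and $g>C_2+1$ on $B_3$. Define $f_0=v+1$ in $B_2$,
$f_0=\min\{v+1,g\}$ in $B_4\setminus B_2$, and $f_0=0$ elsewhere. Then $f_0$ is continuous, $f_0\ge u$ on
$B_1$, and $\M(D^2f_0)\le C_0$ in $\R^2$, with $C_0>0$ independent of $u$. Let $f$ be an inf-convolution
of $f_0$ over $\R^2$. It is semiconcave and non-negative, vanishes outside $B_4$, and satisfies
$\M(D^2f)\le C_0$ almost everywhere. The constants in our final estimates will not depend on $\tau$.

\textit{Step 2: integration over all scales.} Let $D=B_5$. A minimum point of $f+\frac a2|\cdot-y|^2$
either lies in $\bar B_4$ or equals $y$. So Lemma \ref{Lem.Area}$(ii)$ with $V=D$ gives
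\begin{equation}\label{Eq.Scale}
|D\setminus Z_a|\le\int_{Z_a\cap D}\Big(\frac{\tr D^2f}a+\frac{\det D^2f}{a^2}\Big)\,dx .
\end{equation}
Let $a_0\ge1$, to be chosen below, and put $T=\max\{\Theta,a_0\}$. For $a\ge a_0$ the integrand in
\eqref{Eq.Scale} is at most $(1+2\Lambda/a)^2-1=O(1/a)$, where $\Lambda$ is the semiconcavity constant
of $f$. Since $p<1$, this shows that $\int_DT^p<\infty$. It also justifies Fubini's theorem when we
multiply \eqref{Eq.Scale} by $a^{p-1}$ and integrate over $(a_0,\infty)$. The result is
\begin{equation}\label{Eq.Int}
\frac1p\int_D(T^p-a_0^p)\,dx\le\int_DT^p\,\Psi\Big(\frac{D^2f}T\Big)\,dx,\qquad
\Psi(X)=\frac{\tr X}{1-p}+\frac{\det X}{2-p}.
\end{equation}

Suppose $X\ge-I$ and $\M(X)\le0$. Its eigenvalues are $-s\le s'$ with $0\le s\le1$ and $s'\le Ks$. For
fixed $s$, the value $\Psi(X)$ is strictly increasing in $s'$. Put $K_p=(2-p)/p$, so that $K_p>K$. Then
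\[
\Psi(X)\le\frac{(K_p-1)s}{1-p}-\frac{K_ps^2}{2-p}=\frac{2s-s^2}p\le\frac1p .
\]
The first inequality is strict if $s>0$, and the last is strict if $s=0$. By compactness there is
$c>0$ such that $\Psi(X)\le1/p-c$ whenever $X\ge-I$ and $\M(X)\le c$. Choose $a_0=\max\{1,C_0/c\}$. Then
$X=D^2f/T$ satisfies these two conditions almost everywhere, and \eqref{Eq.Int} gives
$c\int_DT^p\le a_0^p|D|/p$. Hence
\begin{equation}\label{Eq.Hess}
|D\setminus Z_a|\le Ca^{-p}\qquad\text{for all }a>0 .
\end{equation}

\textit{Step 3: from contact sets to level sets.} Let $\nu(t)=|\{f>t\}|\le|B_4|$. If $x\in Z_a$ and
$f(x)>2t$, then \eqref{Eq.Touch} shows that $f>t$ on a half disc of radius $\sqrt{2t/a}$. Thus
$\nu(t)\ge\pi t/a$. If $\nu(t)>0$, it follows that $\{f>2t\}$ does not meet $Z_a$ for $a=t/\nu(t)$. By
\eqref{Eq.Hess},
\[
\nu(2t)\le C\big(\nu(t)/t\big)^p,
\]
and this is also true if $\nu(t)=0$. Put $q=p/(1-p)$ and $\beta_k=2^{kq}\nu(2^k)$. Then
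$\beta_{k+1}\le C\beta_k^p$, so $(\beta_k)_{k\ge0}$ is bounded and $\nu(t)\le Ct^{-q}$. Letting
$\tau\to0$, we obtain $|\{u>t\}\cap B_1|\le Ct^{-q}$. As $p\uparrow2/(K+1)$ we have $q\uparrow2/(K-1)$.
\hfill\qed

\medskip
{\bf Proof of Lemma \ref{Lem.Area}.}
Let $F=f+\frac a2|\cdot|^2$ and $g=\co[F]$. The convex function $g$ is finite, so it has a supporting
affine function at every point. Hence $g(x)=F(x)$ exactly when $F$ has a supporting affine function at
$x$, and this is \eqref{Eq.Touch}. By semiconcavity, \eqref{Eq.Touch} forces $f$ to be differentiable at
$x$ with $\xi=\nabla f(x)$. In particular $\xi$ does not depend on $a$, and the rest of $(i)$ follows.

For $z\in\R^n$, the function $\frac12\big(g(\cdot+z)+g(\cdot-z)\big)-(\Lambda+\frac a2)|z|^2$ is convex and
lies below $F$. It therefore lies below $g$. So $g$ is convex and semiconcave, and $\nabla g$ is
Lipschitz. If $x$ minimises $f+\frac a2|\cdot-y|^2$, then $x\in Z_a$ and $\nabla g(x)=ay$. Thus
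$aV\subset\nabla g(Z_a\cap D)$. Since $F-g\ge0$ vanishes on $Z_a$, we have $0\le D^2g\le aI+D^2f$ almost
everywhere on $Z_a$. The area formula gives $(ii)$. \hfill\qed

\medskip
{\bf Proof of Lemma \ref{Lem.Low}.}
Choose $x_0\in\bar B_1$ with $u(x_0)\le1$. We may assume that $|x_0-y|>r$. Let $t$ be the minimum in
question. Since $\M(D^2|x|^{-\gamma})>0$ for $x\ne0$, comparison in $B_4(y)\setminus\bar B_r(y)$ gives
\[
u(x)\ge t\,r^\gamma\big(|x-y|^{-\gamma}-4^{-\gamma}\big).
\]
As $|x_0-y|\le3$ and $\gamma\ge1$, evaluation at $x_0$ yields $1\ge\frac t4(r/3)^\gamma$. \hfill\qed

\medskip
{\bf Proof of Lemma \ref{Lem.P}.}
On $[0,\frac12]$ the function $\psi'(s)=\int_0^s\varphi-s$ is concave and vanishes at both ends. Hence
$0\le\psi'\le\frac12$ there, and $\psi'(s)=\frac12-s$ for $w\le s\le\frac12$. So $\psi$ is a
non-decreasing function of $d$, with $0\le\psi\le d/2$. Where $d\ge10w$ we have
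$\psi\ge9w\cdot\frac25\ge3w$. Also $|\psi^{(k)}|\le Cw^{1-k}\le C\mu^{k-1}$ for $1\le k\le3$.

Write $s_i=\mu\psi(y_i)$ and $S(s)=\sum_{i<j}(e^{-s_i}+e^{-s_j})^{-1}$. Each summand lies between
$\frac12e^{\min\{s_i,s_j\}}$ and $e^{\min\{s_i,s_j\}}$. Its derivatives in $s$ of order at most three are
bounded by a constant times the summand itself. Statements $(i)$ and $(ii)$ follow.

In the situation of $(iii)$ we have $\varphi(y_l)=0$, $\psi''(y_l)=-1$, and $s_l\ge s_j$ for all $j$.
Therefore
\[
\frac{\partial S}{\partial s_l}=\sum_{j\ne l}\frac{e^{-s_l}}{(e^{-s_l}+e^{-s_j})^2}\ge0,\qquad
\frac{\partial^2S}{\partial s_l^2}
=\sum_{j\ne l}\frac{e^{-s_l}(e^{-s_l}-e^{-s_j})}{(e^{-s_l}+e^{-s_j})^3}\le0 .
\]
With $\alpha=\psi'(y_l)^2\le\frac14$, differentiation of \eqref{Eq.P} gives
\[
e^{-\sum_i\psi(y_i)}\,\partial_{ll}P
=(\alpha-1)S+\mu(2\alpha-1)\frac{\partial S}{\partial s_l}
+\mu^2\alpha\frac{\partial^2S}{\partial s_l^2}\le-\frac34S .
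\]
This proves $(iii)$. \hfill\qed

\medskip
{\bf Proof of Proposition \ref{Prop.Step}.}
Put $\mu=G/w$ and $\epsilon=e^{-G}$. Then $1/w\le\mu\le\sqrt K$, and we take $\varphi,\psi,P$ with these
parameters. Below we write $y=x/\eta$. The function $P$ and its derivatives are always evaluated at $y$.

\textit{Definition of $\phi$ and $a'$.} Let $\tilde h_l$ and $\tilde a$ be standard mollifications of
$h_l$ and $a$ with radius $1/(100B)$. Since $|\nabla\log a|\le B$, the function $a$ changes by a factor
of at most $e^{1/100}$ over this distance. By \eqref{Eq.Adm},
\[
|\tilde h_l-h_l|\le\frac a{50},\qquad|\tilde a-a|\le\frac a{50},\qquad
|D^k\tilde h_l|+|D^k\tilde a|\le CB^ka\quad(1\le k\le3).
\]
Put $c_l=\tilde h_l+\frac12\tilde a$, so that
\begin{equation}\label{Eq.cl}
h_l+0.47a\le c_l\le h_l+0.53a,\qquad|c_l|\le2Ba .
\end{equation}
We define
\[
\phi(x)=\eta^2\Big[\sum_lc_l(x)\psi(y_l)+\tilde a(x)\big(nB+1+\epsilon P\big)\Big],\qquad
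a'(x)=\tfrac14a(x)(1+\epsilon P).
\]

\textit{Size estimates.} Since $0\le\psi\le\frac14$, we have $\big|\sum_lc_l\psi(y_l)\big|\le nB\tilde a$.
Hence $\phi\ge\eta^2\tilde a(1+\epsilon P)\ge\eta^2a'$. By Lemma \ref{Lem.P}$(ii)$, $P\le Ce^{\mu/4}$
everywhere and $\epsilon P\ge\frac12e^{2G}$ outside $\Nc_{10w}$. This gives statement $(ii)$.

The function $\phi$ is a sum of $n+2$ terms of the form $\eta^2c(x)\pi(y)$, where
\[
|D^kc|\le CB^{k+1}a,\qquad|D^k\pi|\le C\mu^k(1+\epsilon P)\qquad(0\le k\le3).
\]
Since $B\le\mu/\eta$, the Leibniz rule gives
\[
|D^k\phi|\le CB\mu^k\eta^{2-k}a'\le CB^5K^{11/2}a'\qquad(0\le k\le3).
\]
We also have $|\nabla a'|\le(B+C\mu/\eta)a'$ and $|h_l|+|\nabla h_l|\le4Ba'$. For large $K$ these bounds
prove statement $(iii)$ and the third condition in \eqref{Eq.Adm} for $(h',a')$, with $B'=(BK)^6$.

\textit{The second derivatives.} Collect in $R_l$ the terms of $\partial_{ll}\phi$ in which at least one
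derivative falls on a factor $c$. As $\psi''=\varphi-1$, we obtain
\begin{equation}\label{Eq.hprime}
h_l'=(h_l-c_l)+c_l\,\varphi(y_l)+\epsilon\,\tilde a\,\partial_{ll}P+R_l ,
\end{equation}
where, for large $K$,
\[
|R_l|\le C(\eta B^2\mu+\eta^2B^3)\,a(1+\epsilon P)\le0.01\,a(1+\epsilon P).
\]
By \eqref{Eq.cl}, the first term in \eqref{Eq.hprime} is negative and $c_l\le2G^2a/w$. Now
$\varphi\le C/w$, $|\partial_{ll}P|\le C\mu^2P$ and $G^2/w^2=\mu^2$. Hence $h_l'\le C_1\mu^2a'$ for every
$l$, with $C_1$ depending only on $n$. This is the second condition in \eqref{Eq.Adm}.

For the first condition we distinguish two cases. If $\max_id(y_i)\ge w$, let $l$ attain this maximum.
By Lemma \ref{Lem.P}$(iii)$, \eqref{Eq.cl} and \eqref{Eq.hprime},
\[
h_l'\le-0.47a-0.73\,a\,\epsilon P+0.01\,a(1+\epsilon P)\le-a' .
\]
If $\max_id(y_i)<w$, choose $l$ with $h_l(x)\le-a(x)$. Then $c_l<0$ by \eqref{Eq.cl}, so
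$c_l\varphi(y_l)\le0$. Lemma \ref{Lem.P} gives $P\le Ce^{G/2}$, and therefore
\[
\epsilon P+\epsilon|\partial_{ll}P|\le CKe^{-G/2}\le0.01
\]
for large $K$. By \eqref{Eq.hprime}, $h_l'\le-0.44a$, whereas $a'\le0.26a$. So $h_l'\le-a'$ in this case
too. \hfill\qed

\medskip
{\bf Proof of Proposition \ref{Prop.Block}.}
We call a number dyadic if it is an integer power of $2$.

\textit{Step 1: the parameters.} Let $\omega=nG^2/(C_1K)$, and let $J$ be the largest integer such that
$C_1\omega^{2^{-J}}\le1/100$. For large $K$ we have
\begin{equation}\label{Eq.J}
J\ge1,\qquad2^J\le\log(1/\omega)\le\log K,\qquad\omega^{2^{-J}}>(100C_1)^{-2}.
\end{equation}
Put $w_j=C_1\omega^{2^{j-J}}$ for $0\le j\le J$. Then
\[
w_{j+1}=\frac{w_j^2}{C_1},\qquad\frac{G^2}{w_J}=\frac Kn,\qquad
\frac G{\sqrt K}\le w_j\le\frac1{100}\quad(0\le j<J).
\]
By \eqref{Eq.J},
\begin{equation}\label{Eq.Prod}
\prod_{j=0}^{J-1}w_j=C_1^J\,\omega^{1-2^{-J}}\le C^J\omega .
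\end{equation}
Let $B_0=K^{n+2}$ and $B_{j+1}=(B_jK)^6$; in this proof $B_j$ denotes these numbers and not a ball.
Choose dyadic numbers $\eta_j$ and $r_j$ with
\[
\tfrac12(B_jK)^{-4}<\eta_j\le(B_jK)^{-4},\qquad10w_j\le r_j<20w_j ,
\]
and note that $\eta_{j+1}\le\eta_j/K\le\eta_jr_j$ for $j<J$. Put $\rho=\eta_J$ and $M=e^{G/2}$. We have
$\log B_{j+1}\le12\log B_j$, and $12^J\le(\log K)^{3.6}$ by \eqref{Eq.J}. Therefore
\begin{equation}\label{Eq.Small}
\log B_J+\log(1/\rho)\le C(\log K)^{4.6}=o(G)\qquad\text{as }K\to\infty .
\end{equation}
In particular $M\rho^2\ge K$ for large $K$.

\textit{Step 2: nesting the networks.} Let $\sigma$ be dyadic with $\frac12K^{-n}<\sigma\le K^{-n}$, and
write $Q_s=(s,1-s)^n$. Choose a smooth function $\beta:\R^n\to[0,1]$ with $\beta=0$ on $Q_{3\sigma}$,
$\beta=1$ outside $Q_{2\sigma}$, and $|\nabla\beta|\le C/\sigma$. Put
\[
a_0=e^{-K\beta},\qquad h^0_l=-a_0\quad(1\le l\le n).
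\]
The pair $(h^0,a_0)$ is $(G^2/w_0,B_0)$-admissible. Apply Proposition \ref{Prop.Step} successively with
$(w,B,\eta)=(w_j,B_j,\eta_j)$ for $j=0,\dots,J-1$. This produces functions $\phi_j>0$ and pairs
$(h^{j+1},a_{j+1})$ that are $(G^2/w_{j+1},B_{j+1})$-admissible. With $\Phi=\sum_{j<J}\phi_j$ we have
$h^J_l=\partial_{ll}\Phi-a_0$.

Choose $\zeta\in C_c^\infty(Q_\sigma)$ with $0\le\zeta\le1$, $\zeta=1$ on $Q_{2\sigma}$, and
$|D^k\zeta|\le C\sigma^{-k}$ for $k=1,2$. We claim that
\[
v=\zeta\Phi-\tfrac12|x|^2
\]
is a strict supersolution in $\R^n$. In $Q_{2\sigma}$ we have
$\partial_{ii}v=\partial_{ii}\Phi-1\le h_i^J$ for all $i$. At a given point choose $l$ with
$h_l^J\le-a_J$. Since $h^J_i\le(K/n)a_J$ for all $i$,
\[
L_lv\le-Ka_J+(n-1)\frac Kn\,a_J<0 .
\]
Outside $Q_{2\sigma}$ we have $a_0=e^{-K}$. Parts $(ii)$ and $(iii)$ of Proposition \ref{Prop.Step},
together with \eqref{Eq.J} and \eqref{Eq.Small}, give there
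\[
|D^2(\zeta\Phi)|\le C\sigma^{-2}JB_J\,e^{J\sqrt K-K}\le\tfrac12
\]
for large $K$. So $D^2v\le-\frac12I$ outside $Q_{2\sigma}$, and the claim is proved.

\textit{Step 3: the set $E$.} For $0\le j<J$ let $F_j=\eta_j\Nc_{r_j}$, and let $F=\bigcap_{j<J}F_j$. The
set $F_j$ is $\eta_j\Z^n$-periodic and is a union of closed cubes of the grid $\eta_jr_j\Z^n$. All these
mesh sizes are dyadic, and $\eta_{j+1}\le\eta_jr_j$. Hence $Q\cap F_0\cap\dots\cap F_{j-1}$ is, up to a
null set, a union of period cells of $F_j$. The densities therefore multiply, and \eqref{Eq.Prod} and
\eqref{Eq.J} give
\[
|F\cap Q|\le\prod_{j=0}^{J-1}n(40w_j)^{n-1}\le C^J\omega^{n-1}\le K^{1-n}(\log K)^C .
\]
Let $E$ be the union of the open cubes of the grid $\rho\Z^n$ that lie in $Q_{3\sigma}$ and are not
contained in $F$. Since $\rho$ divides $\sigma$, we have $|E|\ge1-6n\sigma-|F\cap Q|$. This proves
statement $(iii)$.

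Each cube of $E$ is disjoint from some $F_j$, because every $F_j$ is a union of closed cubes of the grid
$\rho\Z^n$. Also $F_j\supset\eta_j\Nc_{10w_j}$, and $a_0=1$ on $E$. Proposition \ref{Prop.Step}$(ii)$
thus gives $a_J\ge4^{-J}e^G$ on $E$. By Proposition \ref{Prop.Step}$(iii)$, \eqref{Eq.J} and
\eqref{Eq.Small},
\begin{equation}\label{Eq.Big}
\Phi\ge\phi_{J-1}\ge\rho^2\,4^{-J}e^G\ge e^{3G/4}\qquad\text{on }E .
\end{equation}

\textit{Step 4: truncation by a paraboloid.} Let $z(x)=M\big(n+2-\frac12|x|^2\big)$, so that
$2M\le z\le(n+2)M$ on $Q$. Let $\chi$ be a smooth concave function on $\R$ with $\chi(s)=s$ for $s\le-1$
and $\chi(s)=0$ for $s\ge1$. Then $0\le\chi'\le1$. On $Q$ define
\[
b=z+\chi(v-z)+\tfrac12|x|^2 .
\]
Where $v-z\le-1$ we have $b=\zeta\Phi\ge0$. Elsewhere $b\ge z-1>0$. Near $\partial Q$ we have
$v\le0\le z-1$ and $\zeta=0$, so $b=0$. Thus $b\in C_c^\infty(Q)$ and $b\ge0$.

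At a point of $Q$ choose $l$ with $L_lv<0$. Since $\chi''\le0$ and $L_lz<0$,
\[
L_l\big(b-\tfrac12|x|^2\big)\le(1-\chi')L_lz+\chi'L_lv<0 .
\]
Outside $Q$ the function $b-\frac12|x|^2$ has Hessian $-I$, so statement $(i)$ holds. Finally,
\eqref{Eq.Big} shows that $v\ge z+1$ on $E$ for large $K$. There $b-\frac12|x|^2=z$, which gives
statement $(ii)$. \hfill\qed

\end{document}
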